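\documentclass[10pt]{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\head}[1]{\smallskip\noindent\textbf{#1}\hspace{5pt}}

\begin{document}
\title{Circuits Compel Communication: Lower Bounds for Arithmetic Secure Multiparty Computation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We prove an exponential lower bound on the communication of unconditionally secure multiparty computation (MPC), for protocols that use the underlying field as a black box. Suppose that $n$ players each hold one field element, and that privacy is required against a $1/s$ fraction of them, for a constant $s$. Then some polynomial requires $2^{\Omega(n^{1/s})}$ field elements to be sent, and circuits with $m$ gates cannot in general be evaluated by sending $n^{O(1)}m^{o(1)}$ elements. The bounds allow constant error and any amount of interaction and local computation. Earlier bounds either were at most $n$ times the input and output length, or assumed that the circuit is evaluated gate by gate.

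We also prove two nearly tight bounds for explicit functions. A polynomial with $m$ monomials can require $\Omega(m)$ field elements to be sent. A circuit with $m$ multiplications can require $\Omega(m/\log m)$ multiplication triples without an honest majority, and that many multiplications from every player with a bare honest majority.
\end{abstract}

\section{Introduction}

Unconditionally secure MPC has become far cheaper since the 1980s. In particular, Dani, King, Movahedi and Saia~\cite{DKMS} use quorums to evaluate a circuit with $m$ gates among $n$ players, each of whom sends $\tilde O(m/n+\sqrt n)$ field elements. Yet the total communication of efficient general protocols still grows with the size of the circuit.

Nothing in the problem obviously demands this. Without privacy, $2n$ messages compute any function, and with fully homomorphic encryption the size of the circuit is irrelevant. Must unconditional privacy be paid for at each gate? Could some cleverer algebra bring the cost down to a fixed polynomial in the length of the inputs? Lower bounds on communication and computation for Monte Carlo MPC are the first open problem posed in~\cite{DKMS}.

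We show that dependence on the circuit is unavoidable for \emph{arithmetic} protocols. This standard class~\cite{IPS,AAB} covers the usual tools of the area: Shamir and packed secret sharing, Reed--Solomon decoding, multiplication triples, random masks and randomly chosen quorums.

\head{Model} The $n$ players are joined by private channels, and player $i$ holds $x_i\in\F_p$. In an arithmetic protocol a player may add, subtract, multiply and divide field elements, load an integer constant, draw a uniformly random element, and test an element for zero. It may also flip coins and compute arbitrarily on bits. Its bits determine what it does next and to whom it sends. The program does not depend on $p$, and its running time has some finite bound that does not depend on $p$. There is no other limit on time, rounds or degree. We charge for the field elements that are sent, and bits are free.

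The adversary is computationally unbounded, but it is static and passive, and messages arrive on a fixed schedule. Weakening the adversary in this way only strengthens a lower bound.

\head{MPC Problem} Let $1\le t<n$, $s=\lceil n/t\rceil$ and $\varepsilon=1/(s+2)$. A protocol computes a polynomial $f$ \emph{$t$-privately at cost $c$} if, for infinitely many primes $p$ and uniformly random inputs $x$:
\begin{enumerate}
\item With probability at least $1-\varepsilon$, every player outputs $f(x)$ and at most $c$ field elements are sent in total.
\item For every set $G$ of at most $t$ players there is a simulator such that $(x,\mathrm{view}_G)$ is within statistical distance $\varepsilon$ of $(x,\mathrm{Sim}(x_G,f(x)))$.
\end{enumerate}

All our hard functions have the same form. Let $\ell\ge1$ satisfy $t+\ell<n$. For an integer polynomial $g$ in $\ell$ variables, put
\[
\xi_a=\sum_{i=1}^n i^a x_i\quad(0\le a\le \ell),\qquad \xi=(\xi_1,\dots,\xi_\ell),\qquad f_g=\xi_0+g(\xi).
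\]
The mask $\xi_0$ ensures that the output says nothing about $\xi$.

\subsection{Our Results}

Our main theorem is the following.

\begin{theorem}\label{t:main}
For every $1\le d\le\ell$ there is an integer polynomial $g$ of degree at most $d$ such that any arithmetic protocol computing $f_g$ $t$-privately has cost
\[
c>(\ell/d)^{\,d^{1/s}-2}-n-2 .
\]
In particular, if $t\le n/2$ and $s$ is a constant, then:
\begin{enumerate}
\item Some polynomial in the $n$ inputs requires cost $2^{\Omega(n^{1/s})}$.
\item For every constant $b$, some circuits of size polynomial in $n$ require cost $\Omega(n^b)$. Hence cost $n^{O(1)}m^{o(1)}$ is not achievable for all circuits with $m$ gates.
\end{enumerate}
\end{theorem}

The other two theorems concern explicit functions with $\ell=1$.

\begin{theorem}\label{t:sparse}
Fix $n,t,m$ and let $g=\sum_{q=1}^m \xi^{D^q}$. For all sufficiently large $D$, any arithmetic protocol computing $f_g$ $t$-privately has cost $c\ge m/2^s-1$.
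\end{theorem}

Thus, when a constant fraction of the players is corrupt and raising to a power counts as one gate, some player must send $\Omega(m/n)$ elements. The bound on the total is tight up to polylogarithmic factors for $m\ge n$ (Section~\ref{s:remarks}).

In the last theorem we also allow extra participants who have no input and are never corrupted, such as a dealer of multiplication triples.

\begin{theorem}\label{t:work}
Let $g=\sum_{q=1}^m\xi^{2^q}$, which can be computed with $m$ multiplications. Consider an arithmetic protocol computing $f_g$ $t$-privately, at any cost, and let $A,B$ be disjoint nonempty sets of at most $t$ players each. For large $p$, the participants outside $A\cup B$ perform $\Omega(m/\log m)$ multiplications and divisions in expectation. In particular:
\begin{enumerate}
\item If $t\ge n/2$, a protocol based on multiplication triples or on oblivious linear evaluations uses $\Omega(m/\log m)$ of them.
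\item If $n=2t+1$ and there is no dealer, every player performs $\Omega(m/\log m)$ operations.
\end{enumerate}
\end{theorem}

Since $m$ triples suffice~\cite{Beaver}, the first item is tight up to the logarithm. The second shows that work cannot be divided among the players, as quorums divide it, when the honest majority is a bare one.

\section{Related Work}

General unconditionally secure MPC is due to Ben-Or, Goldwasser and Wigderson~\cite{BGW} and Chaum, Cr\'epeau and Damg{\aa}rd~\cite{CCD}. Later work lowered the cost per gate to linear in $n$~\cite{DN}, and to polylogarithmic below the optimal threshold~\cite{DIK,DKMS}. Boyle, Goldwasser and Tessaro~\cite{BGT} combine quorums with fully homomorphic encryption to remove the dependence on $m$, against a bounded adversary.

Beaver, Feigenbaum, Kilian and Rogaway~\cite{BFKR} showed that polynomial communication suffices for every function when only $O(\log n)$ players collude. For a constant fraction, Ishai and Kushilevitz~\cite{IK} tied the problem to private information retrieval, which is one reason strong lower bounds have been elusive. Couteau~\cite{Couteau} obtains slightly sublinear online communication for layered circuits, given a dealer. Very recently, every Boolean function on $N$ bits was shown to have a private simultaneous messages protocol of size $N^{O(\log N)}$~\cite{PSM}. That protocol works on the bits of the input, so it lies outside our model. By Theorem~\ref{t:main}, no comparable bound holds for arithmetic MPC.

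\head{Lower Bounds} Damg{\aa}rd, Nielsen, Polychroniadou and Raskin~\cite{DNPR} prove that each multiplication needs communication in protocols that produce a secret sharing of every gate's output. For unrestricted protocols with $n=2t+1$, Damg{\aa}rd, Larsen and Nielsen~\cite{DLN} prove an $\Omega(nm)$ bound, using circuits whose size is proportional to their input length; see also~\cite{DPP,DLS}. Applebaum, Avron and Brzuska~\cite{AAB} prove arithmetic lower bounds for garbling, homomorphic encryption and the online complexity of secure computation, even with computational security. We know of no earlier bound for general interactive protocols, arithmetic or not, that grows faster than $n$ times the input and output length. Likewise, we know of no superlinear bound on the number of oblivious transfers that a function needs~\cite{BIKK}. Theorem~\ref{t:work} addresses the arithmetic form of that problem.

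\head{Techniques} Passing from distributions over large fields to algebraic independence, and then linearizing by derivatives, follows~\cite{DGW,AAB}. Removing unknown functions one at a time by differentiation is Abel's method from web geometry~\cite{PP}. The end of the proof of Theorem~\ref{t:sparse} is a number-on-the-forehead~\cite{CFL} version of Abelson's rank bound~\cite{Abelson}. The final count in Theorem~\ref{t:work} is in the style of Shoup and Smolensky~\cite{SS}.

\section{Preliminaries}

We partition the players into groups $G_1,\dots,G_s$ of size at most $t$, and write $[s]=\{1,\dots,s\}$. All fields other than $\F_p$ have characteristic zero. We use three standard tools.

\head{Derivations} A derivation is an additive map $\delta$ with $\delta(uv)=u\,\delta v+v\,\delta u$. If elements of a field are algebraically independent over a subfield $E$, then some derivation of the field vanishes on $E$ and takes any prescribed values on those elements. Rational functions are algebraically independent over $E$ exactly when their differentials are linearly independent modulo the differentials of $E$. See~\cite[Chapter VIII]{Lang}.

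\head{Ultrapowers} Fix a nonprincipal ultrafilter on an infinite set $I$ of positive integers. Complex sequences indexed by $I$, identified when they agree on a set in the ultrafilter, form a field $\C^\star$ containing $\C$. A polynomial equation holds among classes exactly when it holds on a set of indices in the ultrafilter.

\head{Partition Rank} We use the following lemma of Naslund~\cite{Naslund}.

\begin{lemma}\label{l:prank}
Let $s\ge2$, and let $e_a=(e_{a1},\dots,e_{am})$ for $a\in[s]$ be vectors of variables. Suppose that $\sum_{q=1}^m\kappa_q e_{1q}\cdots e_{sq}$, with every $\kappa_q\neq0$, is a sum of $R$ terms. Suppose each term is the product of a multilinear form in $(e_a)_{a\in T}$ and a multilinear form in $(e_a)_{a\notin T}$, for some $\emptyset\ne T\subsetneq[s]$ depending on the term. Then $R\ge m$.
\end{lemma}

\section{Technical Overview}

A player may apply a function of enormous degree to whatever it has seen. So we can bound neither the degree of the output nor the number of protocols of a given cost. All three proofs use privacy to control these unknown functions.

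\head{Privacy Gives Directions} Over a large field, privacy for a group means that we can move the inputs and the randomness so that $\xi$ changes while the group's view stays fixed. Differentiating in such a direction kills every function of that view, whatever its degree. For example, if $F(\xi)=u(r)+v(r+\xi)$, then one derivative removes $u$ and a second removes $v$, so $F''=0$.

\head{Eliminating the Groups} For Theorem~\ref{t:main}, we first differentiate the protocol with respect to the coefficients of $g$. This writes every monomial in $\xi$ as a combination of about $c$ functions of single views, with multipliers that do not depend on the monomial. There are roughly $\ell^b$ derivatives of order $b$ that fix the first group's view. Once this exceeds $c$, some combination of them removes that group altogether. We repeat for each group. The result is a nonzero differential operator of order roughly $(\log c/\log \ell)^s$ that kills all polynomials of degree $d$. Its order must therefore exceed $d$.

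\head{Hiding Parameters} For Theorem~\ref{t:sparse}, the $m$ powers $\xi^{D^q}$ behave like independent variables when $D$ is large. Moving $\xi$ while one view stays fixed then lets us perturb all $m$ coefficients of $g$ without changing that group's program. After doing this for every group, we have $s$ vectors of parameters, each unknown to one group. The protocol computes their generalized inner product, to which Lemma~\ref{l:prank} applies.

\head{Using Both Sides} For Theorem~\ref{t:work}, privacy against $A$ expresses each $\xi^{2^q}$ as a low-degree function of a few values, with coefficients known to $B$. Privacy against $B$ says that the $2^m$ products of these powers are linearly independent over all that $B$ knows. Comparing dimensions gives the bound.

\section{Our Lower Bounds}

\subsection{From Protocols to Skeletons}

Fix the outcome $\omega$ of all coin flips. The \emph{symbolic run} for $\omega$ executes the protocol over $K=\Q(x,r)$, with the inputs $x$ and the random field elements $r$ as indeterminates. A zero test succeeds when the tested rational function is identically zero. (We regard each division as guarded by such a test.) Let $K_G\subseteq K$ be generated by the inputs, random elements and received field elements of the players in $G$.

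\begin{lemma}\label{l:symbolic}
Suppose a protocol computes $f_g$ $t$-privately at cost $c$, and fix $\sigma\le s$ sets of at most $t$ players. With probability at least $1-(\sigma+1)\varepsilon>0$ over $\omega$, the symbolic run sends at most $c$ field elements, all its players output $f_g$, and $\xi_1,\dots,\xi_\ell$ are algebraically independent over $K_G$ for each of the sets $G$.
\end{lemma}

\begin{proof}
Let $p\to\infty$ along the primes for which the protocol works. There are finitely many $\omega$, and each symbolic run meets finitely many rational functions. By the Schwartz--Zippel lemma, with probability $1-o(1)$ the real run with coins $\omega$ is the symbolic run evaluated at the real $(x,r)$. If the symbolic run has a wrong output or too many messages, then so does the real run with probability $1-o(1)$. Such $\omega$ therefore have probability at most $\varepsilon$.

Now fix $G$. At least $\ell+1$ players lie outside $G$. By the Vandermonde determinant, $(\xi_0,\dots,\xi_\ell)$ is uniform given $x_G$ when $p>n$. Hence $\xi$ is uniform given $(x_G,f_g)$, and so it is uniform given the simulated view.

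Let $v_\omega$ list the field elements in the symbolic view of $G$. Call $\omega$ \emph{leaky} if $\xi_1,\dots,\xi_\ell$ are algebraically dependent over $\Q(v_\omega)$. For each leaky $\omega$, choose an integer polynomial $Q_\omega$ with $Q_\omega(v_\omega,\xi)=0$ and $Q_\omega(v_\omega,\cdot)\ne0$. Consider the test that accepts $(x,v)$ if, for some leaky $\omega$ with $v_\omega$ of the same length as $v$, the polynomial $Q_\omega(v,\cdot)$ is nonzero and vanishes at $\xi$. It accepts the real view with probability at least $\Pr[\omega\text{ is leaky}]-o(1)$. By Schwartz--Zippel it accepts the simulated view with probability $o(1)$. So leaky coins have probability at most $\varepsilon$. A union bound finishes the proof. \qed
\end{proof}

Next we discard the local computation and all surplus randomness.

\begin{definition}
A \emph{skeleton} over a field $k$ has wires $w_1,\dots,w_M$ and sets $V_1,\dots,V_s\subseteq[M]$. Some wires, including the first $n$, are \emph{free}. They are independent formal variables, written collectively as $z$. Every other wire $j$ has an \emph{owner} $o(j)\in[s]$, with $j\in V_{o(j)}$, and
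\[
w_j=u_j\bigl(w_l: l<j,\ l\in V_{o(j)}\bigr)
\]
for a power series $u_j$ over $k$ with no constant term. Thus every wire lies in $k[[z]]$.

Put $\zeta_a=\sum_{i\le n}i^aw_i$ and $\zeta=(\zeta_1,\dots,\zeta_\ell)$. The skeleton \emph{computes} a power series $h$ if $w_M=\zeta_0+h(\zeta)-h(0)$. It is \emph{private} if, for all $i\in[s]$ and $a\in[\ell]$, there is a vector field $X_{ia}=\sum_l\eta_l\,\partial/\partial z_l$ with $\eta_l\in k[[z]]$ such that
\[
X_{ia}w_j=0\ \ (j\in V_i),\qquad X_{ia}\zeta_a=1,\qquad X_{ia}\zeta_b=0\ \ (b\in[\ell],\ b\ne a).
\]
The \emph{shape} of a skeleton consists of $M$, the sets $V_i$, the set of free wires and the owners.
\end{definition}

Fix $\beta\in\C^\ell$ with coordinates algebraically independent over $\Q$.

\begin{lemma}\label{l:skeleton}
If $f_g$ can be computed $t$-privately at cost $c$, then a private skeleton over $\C$ with at most $n+c+1$ wires computes $g(\beta+\zeta)$.
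\end{lemma}

\begin{proof}
Take a symbolic run given by Lemma~\ref{l:symbolic} for $G_1,\dots,G_s$. Let $y_1,\dots,y_M\in K$ be the inputs, then the field elements sent, in order, and finally the output of player 1, regarded as a message to itself. Let $V_i$ index the inputs of $G_i$ and the messages that its members send or receive.

Suppose a member of $G_i$ sends $y_j$, and let $U_j$ be the $K$-span of the $dy_l$ with $l<j$ and $l\in V_i$. By the chain rule, $dy_j\in\rho_j+U_j$, where $\rho_j$ is a combination of differentials of the random elements of $G_i$. Declare $j$ free if $\rho_j$ is not spanned by the $\rho_l$ of the earlier messages sent from $G_i$. Otherwise let $o(j)=i$. Each of those earlier $\rho_l$ lies in $U_j$, so $dy_j\in U_j$ when $j$ is not free.

For $j\ge n$, the differentials $dy_1,\dots,dy_j$ span the same space as $dx_1,\dots,dx_n$ and $\rho_{n+1},\dots,\rho_j$. Different groups have disjoint random elements, so each free $j$ increases the dimension of this space. Hence the free wires have linearly independent differentials.

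Choose a complex point $(x^*,r^*)$ with algebraically independent coordinates at which $\xi=\beta$. No nonzero element of $K$ has a zero or a pole there. So near this point every Jacobian matrix has constant rank, equal to its rank over $K$. Put $w_j=y_j-y_j(x^*,r^*)$. By the constant rank theorem, the free wires are part of a local coordinate system, and every other wire is an analytic function of the earlier wires in $V_{o(j)}$. Let $u_j$ be the Taylor series of this function. The resulting skeleton computes $g(\beta+\zeta)$.

For privacy, choose a maximal set of wires in $V_i$ with independent differentials. The other wires in $V_i$ are functions of these. By Lemma~\ref{l:symbolic}, the chosen wires and $\zeta_1,\dots,\zeta_\ell$ together have independent differentials, so they extend to local coordinates on the space of $z$. Let $X_{ia}=\partial/\partial\zeta_a$ in these coordinates. \qed
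\end{proof}

\begin{lemma}\label{l:limit}
Suppose $f_{g_D}$ can be computed $t$-privately at cost $c$ for every $D$ in an infinite set $I$. Let $h$ be the series over $\C^\star$ whose coefficients are the classes of the coefficients of $g_D(\beta+\zeta)$. Then a private skeleton over $\C^\star$ with at most $n+c+1$ wires computes $h$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:skeleton} for each $D$. There are finitely many shapes, so one of them occurs on a set in the ultrafilter. Take the classes of the coefficients of all the $u_j$ and $X_{ia}$. Each required identity of power series is a family of polynomial equations, each involving finitely many coefficients. These equations pass to the classes. \qed
\end{proof}

\subsection{Eliminating the Groups}

We now prove Theorem~\ref{t:main}. List the exponent vectors $\nu$ in $\ell$ variables with $1\le|\nu|\le d$ as $\nu_1,\nu_2,\dots$, and put
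\[
g_D=\sum_j D^{D^j}\xi^{\nu_j}.
\]

\begin{lemma}\label{l:linear}
Suppose every $f_{g_D}$ can be computed $t$-privately at cost $c$. Then there are a private skeleton over $\C^\star$ with $M\le n+c+1$ wires, and series $\alpha_j\in\C^\star[[z]]$, with the following property. Every monomial $F$ of degree between $1$ and $d$ can be written as
\begin{equation}\label{e:web}
F(\zeta)=\sum_{j\ \mathrm{not\ free}}\alpha_j\,v_{F,j}(w),
\end{equation}
where $v_{F,j}$ is a power series in the wires of $V_{o(j)}$. The $\alpha_j$ do not depend on $F$.
\end{lemma}

\begin{proof}
Let $\theta_{\nu_j}\in\C^\star$ be the class of $D^{D^j}$. These elements are algebraically independent over $\C$. Indeed, for large $D$ the monomials of any fixed nonzero polynomial evaluate to distinct powers of $D$, and the largest one dominates. Lemma~\ref{l:limit} gives a private skeleton with
\[
w_M=\zeta_0+\sum_\nu\theta_\nu\bigl((\beta+\zeta)^\nu-\beta^\nu\bigr).
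\]
Fix $\nu$. Let $\delta$ be a derivation of $\C^\star$ that vanishes on $\C$, sends $\theta_\nu$ to $1$, and sends the other $\theta$'s to $0$. Let it act on power series coefficient by coefficient. It kills the free wires, and for the others
\[
\delta w_j=(\delta u_j)(w)+\sum_{l<j}\frac{\partial u_j}{\partial w_l}(w)\,\delta w_l .
\]
Unrolling this recurrence gives $\delta w_M=\sum_j\alpha_j\,(\delta u_j)(w)$. Here the $\alpha_j$ are sums of products of the partial derivatives, so they do not depend on $\delta$. On the other hand, $\delta w_M=(\beta+\zeta)^\nu-\beta^\nu$. As $\nu$ varies, these polynomials span all polynomials of degree at most $d$ with no constant term. Taking linear combinations gives~\eqref{e:web}. \qed
\end{proof}

\begin{lemma}\label{l:eliminate}
In the setting of Lemma~\ref{l:linear}, $M+1>(\ell/d)^\gamma$, where $\gamma=\lfloor d^{1/s}\rfloor-1$.
\end{lemma}

\begin{proof}
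Suppose not, so that $\gamma\ge1$. Put $b_i=\gamma(\gamma+1)^{i-1}$ and $B_i=b_1+\dots+b_i=(\gamma+1)^i-1$. Then $B_s<d$. Let $\mathcal K$ be the fraction field of $\C^\star[[z]]$, and write $X_i^\nu=X_{i1}^{\nu(1)}\cdots X_{i\ell}^{\nu(\ell)}$. We construct operators
\[
L_i=\sum_{|\nu|=b_i}\lambda_{i\nu}X_i^\nu,\qquad \lambda_{i\nu}\in\mathcal K\text{ not all zero},
\]
such that for every $F$ as in~\eqref{e:web},
\begin{equation}\label{e:stage}
L_i\cdots L_1F(\zeta)=\sum_{o(j)>i}\ \sum_{|\mu|\le B_i}\alpha^{(i)}_{j\mu}\,(\partial^\mu v_{F,j})(w).
\end{equation}
The coefficients $\alpha^{(i)}_{j\mu}\in\mathcal K$ will not depend on $F$. For $i=0$ this is~\eqref{e:web}.

Assume~\eqref{e:stage} for $i-1$. We require $L_i\alpha^{(i-1)}_{j\mu}=0$ whenever $o(j)=i$. These are at most $M(M+1)^{B_{i-1}}$ homogeneous linear equations over $\mathcal K$ in the unknowns $\lambda_{i\nu}$. The number of unknowns is at least
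\[
\binom{\ell}{b_i}\ge(\ell/d)^{b_i}\ge(M+1)^{b_i/\gamma}=(M+1)^{B_{i-1}+1},
\]
so there is a nonzero solution. If $o(j)=i$, every $X_{ia}$ kills $(\partial^\mu v_{F,j})(w)$, and so $L_i$ kills the whole term. To the remaining terms, the product and chain rules add at most $b_i$ derivatives of $v_{F,j}$, with coefficients that do not depend on $F$. This proves~\eqref{e:stage} for $i$.

For $i=s$ the sum is empty. Thus $L=L_s\cdots L_1$ kills every monomial in $\zeta$ of degree between $1$ and $d$.

Now $X_{ia}P(\zeta)=(\partial_aP)(\zeta)$ for every polynomial $P$. The product rule therefore gives elements $\Lambda_\nu\in\mathcal K$, independent of $P$, with
\[
LP(\zeta)=\sum_{1\le|\nu|\le B_s}\Lambda_\nu\,(\partial^\nu P)(\zeta).
\]
The terms of order $B_s$ arise when every derivative falls on $P$. So, as polynomials in new variables $Y$,
\[
\sum_{|\nu|=B_s}\Lambda_\nu Y^\nu=\prod_{i=1}^s\ \sum_{|\nu|=b_i}\lambda_{i\nu}Y^\nu\ne0.
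\]
Choose $\nu$ with $\Lambda_\nu\neq0$ and $|\nu|$ minimal. Then $L\zeta^\nu=\nu!\,\Lambda_\nu\ne0$, although $1\le|\nu|<d$. This is a contradiction. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{t:main}]
If every $f_{g_D}$ can be computed at cost $c$, the two lemmas give $c+n+2>(\ell/d)^\gamma$. Since $\gamma\ge d^{1/s}-2$, some $g_D$ obeys the stated bound.

For the consequences, take $\ell=\lfloor n/4\rfloor$. The first follows with $d=\lfloor\ell/2\rfloor$. For the second, assume $b\ge2$ is an integer and take $d=(b+2)^s$. Then $f_g$ has a circuit with $O(n^d)$ gates and requires cost $\Omega(n^b)$. \qed
\end{proof}

\subsection{Hiding Parameters}

We turn to Theorem~\ref{t:sparse}. Suppose cost $c$ is achievable for infinitely many $D$. It suffices to show that $m\le2^s(c+1)$.

Let $\Delta\in\C^\star$ be the class of $D$, which is transcendental over $\Q$, and put $\lambda_q=\Delta^q$. By Lemma~\ref{l:limit}, a private skeleton over $k_0=\C^\star$ with at most $c+1$ non-free wires computes
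\[
\sum_{q=1}^m\kappa_q(1+\zeta/\beta)^{\lambda_q}.
\]
Here $\kappa_q\ne0$ is the class of $\beta^{D^q}$, and the powers are formal binomial series.

For a field $k_i\supseteq k_0$, let $R_i$ be the commutative $k_i$-algebra with generators $e_{aq}$, for $a\in[i]$ and $q\in[m]$, and relations $e_{aq}e_{aq'}=0$ for all $a,q,q'$. An \emph{$i$-deformation} consists of a private skeleton over some $k_i$, of the same shape as above, and series $\tilde u_j$ over $R_i$ in the same variables as $u_j$ that reduce to $u_j$ when all $e_{aq}=0$. The constant terms of the $\tilde u_j$ are nilpotent, so they define wires $\tilde w_j\in R_i[[z]]$. We require:
\begin{enumerate}
\item[(a)] If $o(j)=a\le i$, then $\tilde u_j$ does not involve $e_a=(e_{a1},\dots,e_{am})$.
\item[(b)] For some nonzero $b,\kappa_1,\dots,\kappa_m\in k_i$, and some $C\in R_i$ of total degree at most one in the $e_{aq}$,
\[
\tilde w_M=\zeta_0+C+\sum_{q=1}^m\kappa_q\,(1+\zeta/b)^{\lambda_q}\prod_{a\le i}(1+e_{aq}).
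\]
\end{enumerate}
The skeleton we started with is a $0$-deformation.

\begin{lemma}\label{l:deform}
For $i\in[s]$, if there is an $(i-1)$-deformation then there is an $i$-deformation.
\end{lemma}

\begin{proof}
We first move the base point without changing the view of group $i$. Let $\pi(\tau)$ be the formal integral curve of $X_{i1}$ with $\pi(0)=0$. Its coordinates lie in $\tau k_{i-1}[[\tau]]$. Put $\sigma_j=w_j(\pi(\tau))$, using the undeformed wires. By privacy, $\zeta(\pi(\tau))=\tau$, and $\sigma_j=0$ for $j\in V_i$. Let $k_i=k_{i-1}((\tau))$, and define
\[
\tilde u'_j(w)=\tilde u_j(\sigma+w)-\sigma_j .
\]
These series give the wires $\tilde w'_j(z)=\tilde w_j(\pi(\tau)+z)-\sigma_j$. Setting all $e_{aq}=0$ gives a skeleton over $k_i$. It is private, as we see by translating the vector fields by $\pi(\tau)$. If $o(j)=i$ then $\tilde u'_j=\tilde u_j$, so its coefficients still lie in $R_{i-1}$. With $E_q=(1+\tau/b)^{\lambda_q}$ and $C'=\zeta_0(\pi(\tau))-\sigma_M\in k_i$, we have
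\[
\tilde w'_M=\zeta_0+C+C'+\sum_q\kappa_qE_q\Bigl(1+\frac{\zeta}{b+\tau}\Bigr)^{\lambda_q}\prod_{a<i}(1+e_{aq}).
\]

The monomials in $1+\tau/b,E_1,\dots,E_m$ are eigenvectors of $(b+\tau)\,d/d\tau$. Their eigenvalues are distinct, because $1,\lambda_1,\dots,\lambda_m$ are linearly independent over $\Q$. Hence $\tau,E_1,\dots,E_m$ are algebraically independent over $k_{i-1}$. Choose derivations $\delta_q$ of $k_i$ that vanish on $k_{i-1}(\tau)$, with $\delta_qE_q=E_q$ and $\delta_qE_{q'}=0$ for $q'\ne q$. Since $e_{iq}e_{iq'}=0$, the map
\[
\phi(y)=y+\sum_q e_{iq}\,\delta_qy\qquad(y\in k_i)
\]
is a ring homomorphism. Extend it to $R_{i-1}\otimes_{k_{i-1}}k_i$ by letting it fix $R_{i-1}$.

Apply $\phi$ to all coefficients of all the $\tilde u'_j$. Each coefficient of a wire is a polynomial in finitely many of these, so the new wires are $\phi(\tilde w'_j)$. The underlying skeleton is unchanged. The series owned by $i$ are fixed by $\phi$, so they do not involve $e_i$. Neither step introduces $e_a$ for $a<i$. Thus (a) holds.

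Finally, $\phi$ fixes $C$, $\kappa_q$ and $b+\tau$. It sends $E_q$ to $E_q(1+e_{iq})$, and it sends $C'$ to an element of degree at most one. Thus (b) holds, with $b+\tau$ and $\kappa_qE_q$ in place of $b$ and $\kappa_q$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{t:sparse}]
Take an $s$-deformation and set $z=0$, so that each wire becomes an element of $R_s$. We have $R_s=\bigoplus_{T\subseteq[s]}R^T$, where $R^T$ is the space of multilinear forms in $(e_a)_{a\in T}$. Write $y^T$ for the component of $y$ in $R^T$. The free wires are zero, and $\tilde w_j^{\emptyset}=0$ for all $j$. Define the subspace
\[
J=\sum_{j\ \mathrm{not\ free}}\ \ \sum_{\emptyset\ne T\subsetneq[s]}\tilde w_j^T\cdot R^{[s]\setminus T}.
\]
We claim by induction on $j$ that $\tilde w_j^{[s]}\in J$. Expand $\tilde u_j$ into monomials, only finitely many of which evaluate to a nonzero element. By (a), the constant term has no component in $R^{[s]}$. Every other term has the form $\tilde w_l\,y$ with $l<j$ and $y\in R_s$. Its component in $R^{[s]}$ is
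\[
\tilde w_l^{[s]}y^{\emptyset}+\sum_{\emptyset\ne T\subsetneq[s]}\tilde w_l^T\,y^{[s]\setminus T},
\]
which lies in $J$. This proves the claim.

Since $s\ge2$, condition (b) gives $\tilde w_M^{[s]}=\sum_q\kappa_qe_{1q}\cdots e_{sq}$. Each element of $J$ is a sum of at most $(c+1)(2^s-2)$ products of the kind in Lemma~\ref{l:prank}. Hence $m\le(c+1)(2^s-2)$. \qed
\end{proof}

\subsection{Counting Multiplications}

We now prove Theorem~\ref{t:work}. Call the participants outside $A\cup B$ \emph{helpers}. Apply Lemma~\ref{l:symbolic} to the two sets $A$ and $B$; its proof is unaffected by extra participants. The coins that it provides have probability at least $1-3\varepsilon\ge1/4$. Fix such coins, and suppose the helpers perform $N$ multiplications and divisions in the symbolic run. It suffices to prove that $N=\Omega(m/\log m)$.

\head{Two Parties} Let Alice play $A$ and let Bob play $B$. They hold each value $v$ of the helpers as a sum $v^A+v^B$, as follows.
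\begin{itemize}
\item If $v$ is a helper's input or random element, or the result of one of the $N$ operations, then $v^A$ is a new indeterminate and $v^B=v-v^A$.
\item Additions and subtractions are done on the shares, and Alice holds the constants.
\item If $A$ sends $v$ to a helper, then $v^A=v$ and $v^B=0$. If a helper sends $v$ to $A$, then Bob sends $v^B$ to Alice. The rules for $B$ are symmetric.
\end{itemize}
Let $K'$ be $K$ with the new indeterminates adjoined. Let $E_A$ and $E_B$ be the subfields generated by the values that Alice and Bob hold. Then $E_A$ lies in the extension of $K_A$ by the new indeterminates $v^A$. Likewise $E_B$ lies in the extension of $K_B$ by the corresponding elements $v-v^A$. Each of these two families is algebraically independent over $K$. Therefore $\xi$ is transcendental over $E_A$ and over $E_B$.

Since $\xi$ and $\xi_0$ are linear in the inputs, and Alice knows $f_g$, we can write $\xi=\xi^A+\xi^B$ and $g(\xi)=g^A+g^B$, with $\xi^A,g^A\in E_A$ and $\xi^B,g^B\in E_B$.

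Let $\mathbf a$ list $\xi^A$ and Alice's shares of the $3N$ operands and results of the $N$ operations. The $j$th operation gives a relation
\[
(v_1^A+v_1^B)(v_2^A+v_2^B)-(v_3^A+v_3^B)=0.
\]
We write it as $\Phi_j(\mathbf a)=0$, where $\Phi_j$ is a polynomial over $E_B$ in $3N+1$ variables. Let $E\subseteq E_A\cap E_B$ be generated by the messages between Alice and Bob. Let $\partial_1,\partial_2,\dots$ be the partial derivatives with respect to a transcendence basis of $E_B$ over $E$, which is finite. They act on polynomials over $E_B$ through the coefficients. Note that $\partial_i\Phi_j$ has degree at most one.

\begin{lemma}\label{l:extend}
Let $\eta_i\in K'$. The derivation $Y=\sum_i\eta_i\partial_i$ from $E_B$ to $K'$ extends to a derivation of $K'$ that vanishes on $E_A$ if and only if
\begin{equation}\label{e:system}
\sum_i\eta_i\,(\partial_i\Phi_j)(\mathbf a)=0\qquad(j=1,\dots,N).
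\end{equation}
\end{lemma}

\begin{proof}
For necessity, differentiate $\Phi_j(\mathbf a)=0$. For sufficiency, observe that $K'$ is a rational function field in two sets of variables. Alice's variables are the inputs and random elements of $A$, together with the new indeterminates. Bob's are the inputs and random elements of $B$, together with his shares of those of the helpers. Define a derivation $X$ to be $0$ on Alice's variables and to equal $Y$ on Bob's.

We check, in order of execution, that $X=0$ on every value Alice holds and $X=Y$ on every value Bob holds. Local operations preserve both properties. So do messages, because $Y$ vanishes on $E$. The remaining case is Bob's share of the result of operation $j$. Both $X$ and, by~\eqref{e:system}, $Y$ satisfy the linear equation obtained by differentiating relation $j$ with Alice's shares held constant. They agree on Bob's shares of the operands. The coefficient of his share of the result is $-1$ for a multiplication, and is the nonzero divisor for a division. So they agree on that share too. \qed
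\end{proof}

\begin{proof}[of Theorem~\ref{t:work}]
Since $\xi$ is transcendental over $E_A$, some derivation of $K'$ vanishes on $E_A$ and sends $\xi$ to $\xi$. Its restriction to $E_B$ has the form $\sum_i\eta_i\partial_i$. Hence the system consisting of~\eqref{e:system} and $\sum_i\eta_i\partial_i\xi^B=\xi$ is solvable. It has $N+1$ equations, and its entries are polynomials over $E_B$ of degree at most one, evaluated at $\mathbf a$. By Cramer's rule it has a solution
\[
\eta_i=P_i(\mathbf a)/Q(\mathbf a),\qquad \deg P_i,\ \deg Q\le N+1,\qquad Q(\mathbf a)\ne0.
\]
Let $X$ be the extension given by Lemma~\ref{l:extend}. Then $X\xi=\xi$, and for $j\ge1$,
\[
X^jg^B=X^jg(\xi)=\sum_{q=1}^m2^{qj}\xi^{2^q}.
\]
For any polynomial $H$ over $E_B$,
\[
X\,\frac{H(\mathbf a)}{Q(\mathbf a)^{2j}}=\frac{\bigl(\sum_iP_i\,(Q\,\partial_iH-2j\,H\,\partial_iQ)\bigr)(\mathbf a)}{Q(\mathbf a)^{2j+2}}.
\]
Start with the constant polynomial $H=g^B$. By induction, $X^jg^B$ has denominator $Q(\mathbf a)^{2j}$ and a numerator of degree at most $2j(N+1)$. The matrix $(2^{qj})_{j,q\in[m]}$ is invertible. Therefore each $\xi^{2^q}$ has the form $H(\mathbf a)/Q(\mathbf a)^{2m}$ with $\deg H\le2m(N+1)$. So does the constant $1$.

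Now multiply $m$ factors, the $q$th being either $1$ or $\xi^{2^q}$. This shows that the $2^m$ elements
\[
Q(\mathbf a)^{2m^2}\,\xi^{2e}\qquad(0\le e<2^m)
\]
are values at $\mathbf a$ of polynomials over $E_B$ of degree at most $2m^2(N+1)$. They are linearly independent over $E_B$, because $\xi$ is transcendental over $E_B$. Counting monomials gives
\[
2^m\le\bigl(2m^2(N+1)+1\bigr)^{3N+1},
\]
and hence $N=\Omega(m/\log m)$.

For the first item of the theorem, let $A$ and $B$ partition the players. The only helper is then the dealer or oracle, which performs one multiplication for each triple or call. For the second item, let $A$ and $B$ cover all the players but one. \qed
\end{proof}

\section{Some Remarks}\label{s:remarks}

An asynchronous protocol, such as that of~\cite{DKMS}, may use only the inputs of a set $S$ of at least $n-t$ players and replace the others by zero. Each player learns whether it is in $S$, and in the ideal execution $S$ is chosen without seeing the good players' inputs. Our proofs cover this variant when $2t+\ell<n$. We restrict the sums defining $\xi_a$ and $\zeta_a$ to $S$. At least $\ell+1$ members of $S$ lie outside any corrupt set, so $\xi$ is still uniform given the simulated view. In a symbolic run $S$ is fixed, and we include it in the shape. Nothing else changes. The choice $\ell=\lfloor n/4\rfloor$ is allowed for all $t<n/3$.

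Theorem~\ref{t:sparse} is nearly tight, by multiplicative masking in the style of Bar-Ilan and Beaver~\cite{BB}. Suppose $t/n$ is a constant below $1/2$. The players share their inputs to a random quorum of size $O(\log n)$. Each member $i$ shares a random nonzero $\rho_i$ and the $m$ values $\rho_i^{-D^q}$. The quorum opens $\xi\prod_i\rho_i$, raises it to each power locally, and removes the masks with secure multiplications. The opened value reveals only whether $\xi=0$, which has probability $1/p$ on random inputs. The cost is $(n+m)\operatorname{polylog}n$, for every $D$.

Our bounds let the field grow while the program stays fixed. They say nothing about a protocol designed for one small field, or about one that reads the binary representation of its inputs. In view of~\cite{PSM}, some restriction of this kind should be expected in any exponential bound. The proofs of Theorems~\ref{t:main} and~\ref{t:sparse} also give no bound on $D$. In Theorem~\ref{t:main} this affects only the constants in the circuit, and not its size or degree.

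\section{Conclusion}

We have shown that the communication of unconditionally secure arithmetic MPC must depend on the function being computed, and can be exponential in a power of the number of inputs. For sparse polynomials, and for the number of multiplication triples, our bounds are within polylogarithmic factors of optimal.

Several questions are left open. With an honest majority and only addition and multiplication gates, Theorem~\ref{t:main} falls short of a bound linear in $m$. Is $\Omega(m)$ communication necessary for such circuits when $m$ is much larger than $n$? Is the exponent $d^{1/s}$ the right one? Finally, must the latency of an efficient arithmetic protocol grow with the depth of the circuit?

\begin{thebibliography}{99}
\bibitem{Abelson} H. Abelson. Lower bounds on information transfer in distributed computations. \emph{J. ACM} 27(2), 1980.
\bibitem{AAB} B. Applebaum, J. Avron, C. Brzuska. Arithmetic cryptography. \emph{J. ACM} 64(2), 2017.
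\bibitem{BB} J. Bar-Ilan, D. Beaver. Non-cryptographic fault-tolerant computing in a constant number of rounds of interaction. PODC 1989.
\bibitem{Beaver} D. Beaver. Efficient multiparty protocols using circuit randomization. CRYPTO 1991.
\bibitem{BFKR} D. Beaver, J. Feigenbaum, J. Kilian, P. Rogaway. Security with low communication overhead. CRYPTO 1990.
\bibitem{BIKK} A. Beimel, Y. Ishai, R. Kumaresan, E. Kushilevitz. On the cryptographic complexity of the worst functions. TCC 2014.
\bibitem{BGW} M. Ben-Or, S. Goldwasser, A. Wigderson. Completeness theorems for non-cryptographic fault-tolerant distributed computation. STOC 1988.
\bibitem{BGT} E. Boyle, S. Goldwasser, S. Tessaro. Communication locality in secure multi-party computation. TCC 2013.
\bibitem{CFL} A. Chandra, M. Furst, R. Lipton. Multi-party protocols. STOC 1983.
\bibitem{CCD} D. Chaum, C. Cr\'epeau, I. Damg{\aa}rd. Multiparty unconditionally secure protocols. STOC 1988.
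\bibitem{Couteau} G. Couteau. A note on the communication complexity of multiparty computation in the correlated randomness model. EUROCRYPT 2019.
\bibitem{DIK} I. Damg{\aa}rd, Y. Ishai, M. Kr{\o}igaard. Perfectly secure multiparty computation and the computational overhead of cryptography. EUROCRYPT 2010.
\bibitem{DLN} I. Damg{\aa}rd, K. G. Larsen, J. B. Nielsen. Communication lower bounds for statistically secure MPC, with or without preprocessing. CRYPTO 2019.
\bibitem{DLS} I. Damg{\aa}rd, B. Li, N. Schwartzbach. More communication lower bounds for information-theoretic MPC. ITC 2021.
\bibitem{DN} I. Damg{\aa}rd, J. B. Nielsen. Scalable and unconditionally secure multiparty computation. CRYPTO 2007.
\bibitem{DNPR} I. Damg{\aa}rd, J. B. Nielsen, A. Polychroniadou, M. Raskin. On the communication required for unconditionally secure multiplication. CRYPTO 2016.
\bibitem{DKMS} V. Dani, V. King, M. Movahedi, J. Saia. Quorums quicken queries: efficient asynchronous secure multiparty computation. arXiv:1310.3486, 2013.
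\bibitem{DPP} D. Data, M. Prabhakaran, V. Prabhakaran. On the communication complexity of secure computation. CRYPTO 2014.
\bibitem{DGW} Z. Dvir, A. Gabizon, A. Wigderson. Extractors and rank extractors for polynomial sources. FOCS 2007.
\bibitem{IK} Y. Ishai, E. Kushilevitz. On the hardness of information-theoretic multiparty computation. EUROCRYPT 2004.
\bibitem{IPS} Y. Ishai, M. Prabhakaran, A. Sahai. Secure arithmetic computation with no honest majority. TCC 2009.
\bibitem{Lang} S. Lang. \emph{Algebra}, revised third edition. Springer, 2002.
\bibitem{Naslund} E. Naslund. The partition rank of a tensor and $k$-right corners in $\F_q^n$. arXiv:1701.04475, Section 2.2.
\bibitem{PP} J. V. Pereira, L. Pirio. \emph{An Invitation to Web Geometry}. Springer, 2015.
\bibitem{PSM} Quasipolynomial-size private simultaneous messages, improved PIR and LDC. arXiv:2612.15483, 2026.
\bibitem{SS} V. Shoup, R. Smolensky. Lower bounds for polynomial evaluation and interpolation problems. FOCS 1991.
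\end{thebibliography}

\end{document}
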